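\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\fol}{\mathscr{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Hol}{Hol}

\title{Hyperbolic entropy of singular holomorphic foliations in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\fol$ be a holomorphic foliation by hyperbolic curves on a compact complex manifold of any dimension. We prove that its hyperbolic entropy is finite if its singularities are non-degenerate. This settles a conjecture of Dinh, Nguy\^en and Sibony. Some condition on the singularities is necessary: in every dimension at least~$4$, we construct Brody-hyperbolic foliations of projective manifolds whose entropy is infinite.
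\end{abstract}

\maketitle

\section{Introduction}

Singular foliations by hyperbolic Riemann surfaces are abundant. By Lins Neto and Soares~\cite{LNS}, the singularities of a generic foliation of degree $d\geq2$ on $\PP^n$ are non-degenerate. By Lins Neto~\cite{LN} and Glutsyuk~\cite{Glu}, all the leaves of a foliation of $\PP^n$ of degree $d\geq 2$ with non-degenerate singularities are hyperbolic. Dinh, Nguy\^en and Sibony~\cite{DNSI,DNSII} proposed to use the Poincar\'e distance in the universal covers of the leaves as a time, and they defined the corresponding Bowen entropy, called the \emph{hyperbolic entropy}. We recall it in Subsection~\ref{subsecdef}. Lower bounds and computations for suspensions were later obtained by Bacher~\cite{Bac3,Bac4}. The most basic question is whether this entropy is finite. To our knowledge, the following statement sums up what was known.

\begin{thm}\label{thmknown}
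The hyperbolic entropy is finite in each of the following cases.
\begin{enumerate}
\item \emph{(Dinh--Nguy\^en--Sibony~\cite{DNSI})} Smooth compact laminations by hyperbolic Riemann surfaces, without singularities.
\item \emph{(Dinh--Nguy\^en--Sibony~\cite{DNSII})} Brody-hyperbolic foliations with linearizable singularities on compact complex surfaces.
\item \emph{(Bacher~\cite{Bac2})} Brody-hyperbolic foliations with non-degenerate singularities on compact complex surfaces.
\end{enumerate}
\end{thm}

It is conjectured in the introduction of~\cite{DNSII} that (2) holds in any dimension. We prove this, and in fact the extension of (3) to any dimension. We also allow singular sets of positive dimension, if they are non-degenerate in the normal direction (Definition~\ref{defnd}).

\begin{thm}\label{mainthm}
Let $\fol=(M,\mathscr L,E)$ be a singular holomorphic foliation by curves on a compact complex manifold of any dimension. Suppose that its leaves are hyperbolic and that $E$ is transversally non-degenerate, for instance that $E$ consists of non-degenerate singular points. Then the hyperbolic entropy of $\fol$ is finite.
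\end{thm}

In particular, a generic foliation of degree $d\geq2$ on $\PP^n$ has finite entropy, for every $n\geq2$. Brody-hyperbolicity is not assumed, because it follows from the other hypotheses. One blow-up also gives generic isolated singularities of every multiplicity.

\begin{cor}\label{cordeg}
Let $\fol$ be a foliation with hyperbolic leaves and finite singular set on a compact complex manifold of dimension $n\geq2$. Suppose that each degenerate singularity has a generator $X_d+O(|z|^{d+1})$, where $X_d$ is homogeneous of degree $d\geq2$, vanishes only at $0$, and induces a section of $T\PP^{n-1}\otimes\mathcal O(d-1)$ with only non-degenerate zeros. Then the hyperbolic entropy of $\fol$ is finite.
\end{cor}

One may then expect every Brody-hyperbolic foliation of a compact complex manifold to have finite entropy. This is false. Below, $N(M,R,\eps)$ is the least number of Bowen balls of radius $\eps$, for the time $R$, that cover $M$.

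\begin{thm}\label{thminf}
Let $M$ be a Kobayashi hyperbolic projective manifold of dimension at least~$4$, for instance a product of four curves of genus~$2$. There are a Brody-hyperbolic foliation $\fol$ on $M$, with singular set of codimension at least~$2$, and a number $\eps>0$ such that
\[N(M,R,\eps)\geq\exp\big(e^{R/6}\big)\]
for all large $R$. In particular, the hyperbolic entropy of $\fol$ is infinite.
\end{thm}

The singular set of this example is not isolated. We do not decide the case of arbitrary isolated singularities, nor that of arbitrary singularities in dimensions $2$ and~$3$.

Let us describe the proofs. The arguments of~\cite{DNSII,Bac2} refine coverings of transversals by disks. As explained in~\cite{Bac2}, the refinement lemma has no analogue for the very eccentric polydisks that occur in higher dimension. We never describe the shape of our cells, and we use no normal form. Instead, we count the cells by their mass, following Gromov's proof of the upper bound for the entropy of a holomorphic map~\cite{Gro}. See also its local version for polynomial-like maps, due to Dinh and Sibony~\cite{DS}.

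Up to time $R$, the holonomy is described by $e^{O(R)}$ compositions of local flows. Each of them is defined only on a complicated open set. The main point is that these sets are sublevel sets of plurisubharmonic functions of size $e^{O(R)}$. The reason is that a long flow near $E$ only requires an \emph{upper} bound for the logarithm of the norm of the vector field. We can therefore gather all the compositions in a single plurisubharmonic function $\Phi$ of size $e^{O(R)}$. The Chern--Levine--Nirenberg inequality bounds its Monge--Amp\`ere mass from above, and Lelong's inequality bounds the mass of each cell from below.

Three ingredients are adapted from earlier work. The estimate of the Poincar\'e metric comes from~\cite{MLN,DNSII,Bac1}. The comparison of two uniformizations through orthogonal projections comes from~\cite{DNSI,DNSII}. Flow steps of logarithmic length are used in~\cite{DNSII,Bac2}. We prove the versions that we need.

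Theorem~\ref{thminf} rests on a resonance in a singularly perturbed linear equation, reminiscent of the phenomenon found by Ackerberg and O'Malley~\cite{AO}. For large integers $T$, we exhibit leaves which detect, in hyperbolic time $O(\log k)$, whether $k$ divides $T$.

Section~\ref{secprel} contains the definitions and the local estimates. Section~\ref{secreduc} gives a criterion for an open set to lie in a Bowen ball. Section~\ref{secwords} encodes the holonomy by words and attaches a plurisubharmonic weight to each word. Section~\ref{secend} completes the proofs of Theorem~\ref{mainthm} and Corollary~\ref{cordeg}. Section~\ref{secinf}, which uses only the definitions, proves Theorem~\ref{thminf}.

\subsection*{Notations}
The unit disk $\D$ carries the Poincar\'e metric $2|d\zeta|/(1-|\zeta|^2)$. We write $\D_R(\xi)$ for the hyperbolic disk of center $\xi$ and radius $R$, and $\D_R=\D_R(0)$. The Poincar\'e metric of $\D$ or of a leaf, its norm and its distance are denoted by $g_P$, $\|\cdot\|_P$ and $d_P$. We fix a Hermitian metric $g_M$ on $M$, with distance $d$, and we let $n=\dim M$. Euclidean norms are denoted by $|\cdot|$. The letters $c,C$ stand for positive constants that may change from line to line. They depend neither on the points considered nor on $R$, which is always assumed large. We write $A\asymp B$ for $cB\leq A\leq CB$, and psh for plurisubharmonic.

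\section{Preliminaries}\label{secprel}

\subsection{Leafwise Poincar\'e metric and hyperbolic entropy}\label{subsecdef}

A singular holomorphic foliation $\fol=(M,\mathscr L,E)$ is given by local holomorphic vector fields, its \emph{generators}, which are not identically zero and which differ on overlaps by nowhere vanishing factors. Their zero set is $E$, and $\mathscr L$ is the induced regular foliation of $M\setminus E$. The \emph{leaves} are those of $\mathscr L$. We suppose that they are all hyperbolic. For $x\notin E$, let $L_x$ be the leaf through $x$, and let $\phi_x\colon\D\to L_x$ be a universal covering with $\phi_x(0)=x$. For $x\in E$, let $\phi_x\equiv x$. Define $\eta$ on $M\setminus E$ by the identity $g_M=\eta^2g_P$ along the leaves. The foliation is \emph{Brody-hyperbolic} if $\eta$ is bounded.

Following~\cite{DNSI}, the \emph{Bowen distance} is
\[d_R(x,y)=\inf_{\theta\in\mathbb R}\ \sup_{\zeta\in\overline\D_R}d\big(\phi_x(\zeta),\phi_y(e^{i\theta}\zeta)\big),\qquad x,y\in M.\]
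Let $N(M,R,\eps)$ be the least number of open $d_R$-balls of radius $\eps$ that cover $M$. The \emph{hyperbolic entropy} is
\[h(\fol)=\sup_{\eps>0}\ \limsup_{R\to+\infty}\frac1R\log N(M,R,\eps).\]

\begin{defn}\label{defnd}
The set $E$ is \emph{transversally non-degenerate} if each $a\in E$ has coordinates $(z',z'')\in\C^{n-k}\times\C^k$, with $1\leq k\leq n$, in which $E=\{z''=0\}$ and a generator $(X',X'')$ has an invertible matrix $\frac{\partial X''}{\partial z''}(a)$.
\end{defn}

For $k=n$, this is the usual notion of non-degenerate singularity. Until the end of the proof of Theorem~\ref{mainthm}, $\fol$ satisfies the hypotheses of that theorem.

\subsection{Geometric setup}

Put $\rho=\min(d(\cdot,E),e^{-1})$ and $\ell=-\log\rho\geq1$, with $\rho=e^{-1}$ if $E$ is empty. We fix $r\in(0,e^{-4})$ and finitely many open sets $U_\alpha$. Each of them comes with a chart $z_\alpha$ onto the unit ball, a generator $X_\alpha$, viewed as a map to $\C^n$, and a holomorphic map $\sigma_\alpha$ to some $\C^k$. These data are defined near $\overline U_\alpha$. With $U_\alpha(s)=\{|z_\alpha|<s\}$, we require the following.
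\begin{enumerate}[label=(A\arabic*)]
\item The $U_\alpha(r)$ cover $M$. If $U_\alpha(4r)$ meets $U_\beta(r)$, then $U_\alpha(4r)\subset U_\beta$.
\item $|X_\alpha|\leq r^2$, $\|DX_\alpha\|\leq1$, $|\sigma_\alpha|\leq e^{-1}$ and $|X_\alpha|\asymp|\sigma_\alpha|\asymp\rho$.
\item Either $\sigma_\alpha$ is constant (\emph{regular chart}), or $z_\alpha$ is obtained from coordinates as in Definition~\ref{defnd} by a translation and a dilation, $\sigma_\alpha$ is a constant multiple of $z''$, and $|d\sigma_\alpha(X_\alpha)|\asymp|\sigma_\alpha|$ (\emph{singular chart}).
\end{enumerate}
To obtain them, note that in Definition~\ref{defnd} we have $X=A(z)z''$, for a holomorphic matrix $A$ whose lower block is invertible near $a$. Take a finite atlas made of such charts and of charts away from $E$. Every point is the center of a coordinate ball of fixed radius in one of them, and we rescale these balls to radius~$1$. The second half of (A1) then holds for small $r$. Finally, extract a finite covering and multiply the generators by a small constant.

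Put $\ell_\alpha=-\log|X_\alpha|$. Then $\ell_\alpha\geq8$ and $\ell_\alpha\asymp\ell$. Let $\varphi_\alpha^t$ be the flow of $X_\alpha$. By Gr\"onwall's lemma, $|X_\alpha(\varphi^t_\alpha(p))|\leq e^{|t|}|X_\alpha(p)|$. In time $|t|\leq\ell_\alpha(p)/2$, the point $p$ thus moves by at most $|X_\alpha(p)|^{1/2}\leq r$. Hence
\begin{equation}\label{flow}
p\in U_\alpha(3r),\quad|t|\leq\ell_\alpha(p)/2\qquad\Longrightarrow\qquad\varphi_\alpha^t(p)\text{ is defined and lies in }U_\alpha(4r).
\end{equation}

For Brody-hyperbolic foliations with isolated singularities, the next lemma is~\cite[Proposition~4.2]{Bac1}. See also~\cite{MLN} and~\cite[Proposition~3.3]{DNSII}.

\begin{lem}\label{lemeta}
We have $\eta\asymp\rho\ell$, that is, $\|X_\alpha\|_P\asymp1/\ell$. In particular, $\fol$ is Brody-hyperbolic, and there is $C_0>0$ such that
\begin{equation}\label{lip}
|\log\ell(p)-\log\ell(q)|\leq C_0\,d_P(p,q)\qquad\text{for $p,q$ in the same leaf.}
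\end{equation}
\end{lem}

\begin{proof}
The inequality $\|X_\alpha\|_P\leq4/\ell_\alpha$ on $U_\alpha(r)\setminus E$ follows from~\eqref{flow} and the Schwarz lemma. It gives $\eta\geq c\rho\ell$.

Consider a singular chart, and put $\sigma=\sigma_\alpha$ and $v=-\log|\sigma|\geq1$. On a leaf, let $t$ be the flow time and $\dot\sigma=d\sigma(X_\alpha)$. The curvature of the metric $|dt|/v$ is the opposite of
\[4v^2\,\partial_t\partial_{\bar t}(-\log v)=\frac{|\langle\dot\sigma,\sigma\rangle|^2}{|\sigma|^4}+2v\left(\frac{|\dot\sigma|^2}{|\sigma|^2}-\frac{|\langle\dot\sigma,\sigma\rangle|^2}{|\sigma|^4}\right)\geq\frac{|\dot\sigma|^2}{|\sigma|^2}\geq c.\]
By the Ahlfors--Schwarz lemma, every holomorphic map $f\colon\D\to U_\alpha$ with values in a leaf satisfies
\begin{equation}\label{local}
\|f'(0)\|_{g_M}\leq C\,(\rho\ell)(f(0)).
\end{equation}

Suppose that $\eta$ is unbounded. Brody's reparametrization lemma~\cite{Bro} gives holomorphic disks $f_j$, each with values in a leaf, that converge locally uniformly to a non-constant map $f\colon\C\to M$. Assume that $f(\zeta_0)\in E$. For large $j$, the $f_j$ send a fixed neighbourhood of $\zeta_0$ into a singular chart. Since $\rho$ is $1$-Lipschitz, \eqref{local} shows that the functions $\log\ell\circ f_j$ are uniformly Lipschitz near $\zeta_0$. They tend to $+\infty$ at $\zeta_0$, hence uniformly near $\zeta_0$. By~\eqref{local} again, $f_j'\to0$ there, so $f$ is constant, which is absurd. Therefore $f$ avoids $E$. It then takes its values in a leaf, which contradicts hyperbolicity.

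So $\eta$ is bounded. For $x\notin E$ close to $E$, the map $\phi_x$ thus sends a disk of fixed radius into a singular chart, and~\eqref{local} gives $\eta\leq C\rho\ell$. Away from $E$, this inequality follows from the boundedness of $\eta$. It implies~\eqref{lip}, because $\rho$ is $1$-Lipschitz.
\end{proof}

\subsection{Local orthogonal projection}

On $U_\alpha\setminus E$, put $g_\alpha=|dz_\alpha|^2+|d\sigma_\alpha|^2/|\sigma_\alpha|^2$. A partition of unity on $M$ glues the $g_\alpha$ into a Hermitian metric $g_*$ on $M\setminus E$, with distance $d_*$. For $p\in U_\alpha\setminus E$, define on $U_\alpha$ the holomorphic map
\[\nu_{\alpha,p}=\left(z_\alpha-z_\alpha(p),\ \frac{\sigma_\alpha-\sigma_\alpha(p)}{|\sigma_\alpha(p)|}\right).\]
The foliation has bounded geometry with respect to $g_*$, in the following sense.

\begin{lem}\label{lemgeom}
\begin{enumerate}
\item We have $g_*\asymp g_\alpha$ on $U_\alpha\setminus E$. Hence $g_M\leq Cg_*$, and $g_*\asymp\ell^2g_P$ along the leaves.
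\item If $|\nu_{\alpha,p}(q)|$ is small enough, then $d_*(p,q)+|\ell_\alpha(p)-\ell_\alpha(q)|\leq C|\nu_{\alpha,p}(q)|$.
\item Each $p\notin E$ has a holomorphic flow box $\kappa_p\colon\D\times\D^{n-1}\to M\setminus E$, with plaques $\D\times\{w\}$ and $\kappa_p(0)=p$, on which $\rho\asymp\rho(p)$. Uniformly in $p$, the metrics $\kappa_p^*g_*$ are equivalent to the Euclidean metric and bounded in every $\mathscr C^m$ norm.
\end{enumerate}
\end{lem}

\begin{proof}
Let $p\in U_\alpha\setminus E$. In a regular chart, use the coordinates $y=z_\alpha-z_\alpha(p)$. In a singular chart, use $y=\big(z'-z'(p),(z''-z''(p))/|z''(p)|\big)$. On a ball $\{|y|<c\}$ of uniform radius, we have $\rho\asymp\rho(p)$ and $g_\alpha\asymp|dy|^2$. There, $X_\alpha$ is a holomorphic vector field of norm $\asymp1$, by (A2) and (A3).

Let $U_\beta$ be a chart that meets this ball. If $c$ is small, the data of $U_\beta$ are defined on the whole ball. The maps $z_\beta$, $\sigma_\beta/\rho(p)$ and $X_\beta/\rho(p)$ are holomorphic and bounded on it, and the norms of the last two are bounded below. By the Cauchy estimates, on the half ball, $g_\beta$ is bounded in every $\mathscr C^m$ norm and $\ell_\beta$ has bounded gradient. In particular $g_\beta\leq Cg_\alpha$ at $p$, and symmetrically. With Lemma~\ref{lemeta}, this gives (1) and (2). For (3), straighten $X_\alpha$ in the coordinates $y$, on a smaller ball of uniform radius.
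\end{proof}

Write $(t,w)$ for the coordinates of $\kappa_p$, and $\pi_p=w\circ\kappa_p^{-1}$. Let $\Sigma_p$ be the image, under the exponential map of $g_*$, of a small ball of fixed radius in the orthogonal complement of $T_p\fol$. By Lemma~\ref{lemgeom}(3), the implicit function theorem applies with uniform constants. So for $|t|,|w|<c$, the transversal $\Sigma_{\kappa_p(t,0)}$ meets the plaque $\{\pi_p=w\}$ at exactly one point $\kappa_p(T_p(t,w),w)$. The function $T_p$ is smooth and uniformly bounded in $\mathscr C^2$ norm, and $T_p(t,0)=t$. Hence
\begin{equation}\label{proj}
\|T_p(\cdot,w)-\id\|_{\mathscr C^1}\leq C|w|.
\end{equation}

\subsection{Two classical inequalities}

We use the following facts, for which we refer to~\cite[Chapter~III]{Dem}.
\begin{enumerate}[label=(P\arabic*)]
\item (Chern--Levine--Nirenberg, Bedford--Taylor.) If $\Phi$ is a bounded continuous psh function on the unit ball of $\C^n$, then $(dd^c\Phi)^n$ is a positive measure, whose mass on the ball of radius $1/2$ is at most $C\|\Phi\|_\infty^n$. On any open set where $\Phi'$ and $\Phi-\Phi'$ are continuous and psh, we have $(dd^c\Phi)^n\geq(dd^c\Phi')^n$.
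\item (Lelong.) If $Z$ is a closed $n$-dimensional complex submanifold of the ball $\{|w|<\delta\}$ of $\C^q$ and $0\in Z$, then $\int_Z(dd^c|w|^2)^n\geq c_n\delta^{2n}$. The constant $c_n>0$ does not depend on $q$.
\end{enumerate}

\section{Reduction to holonomy cells}\label{secreduc}

For $x\notin E$ and $\zeta\in\D$, let $\Hol_\zeta$ be the holonomy germ along $\phi_x([0,\zeta])$, written in the transverse coordinates of the boxes $\kappa_x$ and $\kappa_{\phi_x(\zeta)}$.

\begin{defn}
A connected open set $W\ni x$ is an \emph{$R$-cell centered at $x$} if there are holomorphic maps $H_\zeta\colon W\to M\setminus E$, for $\zeta\in\D_R$, such that $H_0=\id$ and
\begin{enumerate}[label=(\alph*)]
\item $d_*(H_\zeta(y),\phi_x(\zeta))\leq e^{-2R}$ for all $y\in W$;
\item $\pi_{\phi_x(\zeta)}\circ H_\zeta=\Hol_\zeta\circ\pi_x$ near $x$.
\end{enumerate}
\end{defn}

No regularity in $\zeta$ is required. The next statement plays the role of~\cite[Proposition~3.6]{DNSII}. Its proof follows~\cite[Section~2]{DNSI}, with a linear $\bar\partial$-equation in place of the Beltrami equation.

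\begin{prop}\label{propcell}
There is $c_1\in(0,1)$ such that, if $W$ is an $R$-cell centered at $x$, then $d_{c_1R}(x,y)\leq Ce^{-c_1R}$ for all $y\in W$.
\end{prop}

\begin{proof}
Fix $y\in W$. For $\zeta\in\D_R$, let $P_\zeta$ be the plaque of $\kappa_{\phi_x(\zeta)}$ that contains $H_\zeta(y)$. Let $\psi(\zeta)$ be its intersection point with $\Sigma_{\phi_x(\zeta)}$. By (a) and~\eqref{proj}, $\psi(\zeta)$ is joined to $H_\zeta(y)$ by a path in $P_\zeta$ of $g_*$-length $O(e^{-2R})$. Thus
\begin{equation}\label{psiclose}
d(\psi(\zeta),\phi_x(\zeta))\leq Ce^{-2R}.
\end{equation}

Fix $\zeta$ and put $p=\phi_x(\zeta)$. For $\xi$ close to $\zeta$, the set $H_\xi(W)$ lies in the box $\kappa_p$. By (b) and the homotopy invariance of holonomy, $\pi_p\circ H_\xi=\pi_p\circ H_\zeta$ near $x$. This identity extends to the connected set $W$. So $H_\xi(y)$ lies in $P_\zeta$, and so does $\psi(\xi)$. Writing $\phi_x(\xi)=\kappa_p(t(\xi),0)$, we obtain
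\[\psi(\xi)=\kappa_p\big(T_p(t(\xi),w),w\big)\]
near $\zeta$, where $w$ is constant and $|w|\leq Ce^{-2R}$. Hence $\psi$ is a smooth map from $\D_R$ to a leaf. This leaf is $L_y$, and $d_P(\psi(0),y)\leq Ce^{-2R}$, because $H_0=\id$. Lift $\psi$ to a map $\Psi\colon\D_R\to\D$ with $\phi_y\circ\Psi=\psi$ and $|\Psi(0)|\leq Ce^{-2R}$.

On every plaque of $\kappa_p$, the Poincar\'e metric is comparable to $|dt|/\ell(p)$. So by~\eqref{proj} there is a constant $\Lambda\geq1$ such that, for the Poincar\'e metrics,
\begin{equation}\label{dPsi}
\|d\Psi\|\leq\Lambda,\qquad\|(d\Psi)^{-1}\|\leq\Lambda,\qquad\|\bar\partial\Psi\|\leq Ce^{-2R}.
\end{equation}
Lifting the geodesics issued from $\Psi(0)$ gives an inverse branch $\Xi\colon\D_S\to\D_R$ of $\Psi$, where $S=R/(2\Lambda)$. It satisfies $|\Xi(0)|\leq Ce^{-2R}$ and the bounds~\eqref{dPsi}.

In Euclidean terms, $|\bar\partial\Psi|$ and $|\bar\partial\Xi|$ are $O(e^{-R})$. Subtracting their Cauchy transforms and constants, we get holomorphic functions $f$ on $\D_R$ and $g$ on $\D_S$ with
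\[f(0)=g(0)=0,\qquad|f-\Psi|\leq Ce^{-R},\qquad|g-\Xi|\leq Ce^{-R}.\]
On $\D_1$ we have $f\circ g=\id+O(e^{-R})$, so $f'(0)g'(0)=1+O(e^{-R})$. The Schwarz lemma gives $|g'(0)|\leq1+Ce^{-S}$. Therefore $|f'(0)|\geq1-Ce^{-S}$.

Let $\theta=\arg f'(0)$ and $u(\zeta)=e^{-i\theta}f(\zeta)/\zeta$. Then $|u|\leq1+Ce^{-R}$ on $\D_R$, and $u(0)\geq1-Ce^{-S}$. The Borel--Carath\'eodory inequality yields $|u-1|\leq Ce^{-2S/3}$ on $\overline\D_{S/3}$. On this disk, it follows that $d_P(\Psi(\zeta),e^{i\theta}\zeta)\leq Ce^{-S/3}$. Since $\eta$ is bounded, this and~\eqref{psiclose} prove the proposition, with $c_1=1/(6\Lambda)$.
\end{proof}

\section{Encoding the hyperbolic dynamics}\label{secwords}

\subsection{Words and their weights}

A \emph{move} is a triple $s=(\alpha,k,t)$, where $\alpha$ is the index of a chart, $k\geq0$ is an integer, and $t\in\C$ satisfies $|t|\leq2^k$. Its \emph{weight} is the function
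\[q_s=\max\left\{0,\ \frac{|z_\alpha|}r-2,\ 2+2^{-k-1}\log|X_\alpha|\right\}\qquad\text{on }U_\alpha.\]
It is continuous and psh, and $0\leq q_s\leq1/r$. It is essential that this bound does not depend on $k$. By~\eqref{flow}, $f_s=\varphi_\alpha^t$ is a holomorphic map from $\{q_s<1\}$ to $U_\alpha(4r)$. Moreover,
\begin{equation}\label{qzero}
q_s=0\quad\text{wherever}\quad|z_\alpha|\leq2r\ \text{ and }\ \ell_\alpha\geq2^{k+2}.
\end{equation}

A \emph{word} of length $m\geq0$ is a sequence $\omega=(s_0,\dots,s_{m-1};\alpha_m)$, where the $s_j=(\alpha_j,k_j,t_j)$ are moves and $U_{\alpha_j}(4r)\subset U_{\alpha_{j+1}}$ for $j<m$. Its \emph{origin} is $\alpha_0$ and its \emph{end} is $\alpha(\omega)=\alpha_m$. Its \emph{prefixes} are the words $\omega_j=(s_0,\dots,s_{j-1};\alpha_j)$, for $0\leq j\leq m$. We put $F_\omega=f_{s_{m-1}}\circ\dots\circ f_{s_0}$, and $F_\omega=\id$ if $m=0$.

\begin{lem}\label{lemweight}
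For every word $\omega$ of length $m$, there is a continuous psh function $G_\omega$ on $U_{\alpha_0}$, with $0\leq G_\omega\leq(2/r)^m$, such that
\begin{enumerate}
\item $F_\omega$ is a well-defined holomorphic map from $\{G_\omega<1\}$ to $U_{\alpha_m}$;
\item $G_\omega(y)=0$ if and only if $q_{s_j}(F_{\omega_j}(y))=0$ successively for $j=0,\dots,m-1$.
\end{enumerate}
\end{lem}

\begin{proof}
For $m=0$, take $G_\omega=0$. For $m\geq1$, let $\omega'=\omega_{m-1}$ and define inductively
\[G_\omega=\begin{cases}\max\left(\frac2rG_{\omega'},\ q_{s_{m-1}}\circ F_{\omega'}\right)&\text{on }\{G_{\omega'}<1\},\\[2pt]\frac2rG_{\omega'}&\text{on }\{G_{\omega'}>\frac12\}.\end{cases}\]
The two formulas agree on the overlap, because $q_{s_{m-1}}\leq1/r$. So $G_\omega$ is continuous and psh. If $G_\omega(y)<1$, then $G_{\omega'}(y)<1$ and $q_{s_{m-1}}(F_{\omega'}(y))<1$, which gives (1). The bound and (2) are immediate.
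\end{proof}

\subsection{Exponentially many words suffice}

With $C_0$ as in~\eqref{lip}, put
\[Y_R=\{x\in M\setminus E\,;\ \ell(x)\leq e^{(C_0+1)R}\},\qquad J=\big\lceil e^{(2C_0+2)R}\big\rceil,\qquad\delta=e^{-3R}.\]
By~\eqref{lip} and (A2), for $x\in Y_R$ and every $\alpha$,
\begin{equation}\label{depth}
\ell_\alpha\leq J\quad\text{and}\quad|\sigma_\alpha|\geq e^{-J}\qquad\text{on }\phi_x(\D_{R+1})\cap U_\alpha.
\end{equation}

\begin{lem}\label{lemcode}
There is a set $\Omega$ of at most $e^{CR}$ words, of length at most $CR$ and closed under taking prefixes, with the following property. For $x\in Y_R\cap U_{\alpha_0}(r)$ and $\zeta\in\D_R$, there are a word $\omega=\omega(x,\zeta)\in\Omega$ of origin $\alpha_0$ and points $\zeta_0=0,\zeta_1,\dots,\zeta_m\in\D_{R+1}$ such that, with $p_j=\phi_x(\zeta_j)$,
\begin{enumerate}
\item $p_j\in U_{\alpha_j}(r)$ for $j\leq m$, while $\ell_{\alpha_j}(p_j)\geq2^{k_j+3}$ and $p_{j+1}=f_{s_j}(p_j)$ for $j<m$;
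\item the path $\lambda\mapsto\varphi_{\alpha_j}^{\lambda t_j}(p_j)$, $\lambda\in[0,1]$, is homotopic in $L_x$ to $\phi_x([\zeta_j,\zeta_{j+1}])$;
\item the path $\phi_x([\zeta_m,\zeta])$ has $g_*$-length at most $C\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a small constant $\hbar\in(0,1)$ and let $m=\lceil R/\hbar\rceil$. Cut $[0,\zeta]$ into $m$ pieces of equal hyperbolic length, with endpoints $\xi_0=0,\dots,\xi_m=\zeta$. We construct $\zeta_j\in\D_\hbar(\xi_j)$ by induction. Given $\zeta_j$, choose $\alpha_j$ with $p_j\in U_{\alpha_j}(r)$; for $j=0$ it is prescribed. Define $k_j\geq0$ by
\[2^{k_j+3}\leq\ell_{\alpha_j}(p_j)<2^{k_j+4}.\]

Since $\eta$ is bounded and $\hbar$ is small, $\phi_x$ maps $D=\D_{3\hbar}(\zeta_j)$ into $U_{\alpha_j}$. On $D$, write $\phi_x'=\tau'\,X_{\alpha_j}\circ\phi_x$, where $\tau$ is holomorphic and $\tau(\zeta_j)=0$. By Lemma~\ref{lemeta}, the norm of $d\tau$ for the Poincar\'e metric lies between $C_1^{-1}2^{k_j}$ and $C_12^{k_j}$ on $D$, with $C_1$ independent of $\hbar$. If $3C_1\hbar\leq1$, we get $|\tau|\leq2^{k_j}$, and so $\phi_x=\varphi_{\alpha_j}^{\tau}(p_j)$ on $D$.

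The disk $D$ contains $\D_\hbar(\xi_{j+1})$. Put $\eps_0=\hbar/C_1$. Every segment issued from $\tau(\xi_{j+1})$ of length less than $\eps_02^{k_j}$ lifts under $\tau$ to a path in $\D_\hbar(\xi_{j+1})$ issued from $\xi_{j+1}$. Let $t_j$ be a point closest to $\tau(\xi_{j+1})$ in the lattice
\[\eps_02^{k_j}\Z[i]\quad\text{if }j<m-1,\qquad\qquad\delta\,\Z[i]\quad\text{if }j=m-1.\]
Let $\zeta_{j+1}$ be the endpoint of the lift of the segment from $\tau(\xi_{j+1})$ to $t_j$. Then $\tau(\zeta_{j+1})=t_j$, so $|t_j|\leq 2^{k_j}$ and (1) holds. By (A1), we have built a word. The two paths in (2) are the images under $t\mapsto\varphi^t_{\alpha_j}(p_j)$ of two paths from $0$ to $t_j$ in the disk $\{|t|\leq2^{k_j}\}$, so they are homotopic. Finally, $d_P(\zeta_m,\zeta)\leq C\delta2^{-k_{m-1}}$, and (3) follows from Lemma~\ref{lemgeom}(1).

Let $\Omega$ consist of the words obtained in this way and of their prefixes. By~\eqref{depth}, $2^{k_j}\leq J$. By~\eqref{lip}, $|k_{j+1}-k_j|\leq C$. There are thus $O(R)$ choices for $k_0$ and $O(J^2\delta^{-2})$ choices for $t_{m-1}$. For every other entry, the number of choices is bounded once the preceding entries are known. Hence $\card\Omega\leq CR\,J^2\delta^{-2}C^m\leq e^{CR}$.
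\end{proof}

\section{End of proof of Theorem~\ref{mainthm}}\label{secend}

\subsection{A global potential}

Fix an index $\alpha_0$, and let $\Omega^0$ be the set of words of $\Omega$ with origin $\alpha_0$. On each $U_\alpha$, consider the smooth psh function
\[u_\alpha=|z_\alpha|^2+\sum_{j=0}^J\log\big(1+e^{2j}|\sigma_\alpha|^2\big).\]
We have $0\leq u_\alpha\leq B$, where $B=(J+1)^2+1$. We claim that, if $p\in U_\alpha$ and $|\sigma_\alpha(p)|\geq e^{-J}$, then
\begin{equation}\label{hess}
dd^cu_\alpha\geq c\,dd^c|\nu_{\alpha,p}|^2\qquad\text{on }\{|\nu_{\alpha,p}|<1\}.
\end{equation}
Indeed, pick $j\leq J$ with $1\leq e^j|\sigma_\alpha(p)|\leq e$. The map $w=e^j\sigma_\alpha$ satisfies $|w|\leq2e$ on this set, and $dd^c\log(1+|w|^2)\geq(1+|w|^2)^{-2}dd^c|w|^2$.

For $\omega\in\Omega^0$, define on $U_{\alpha_0}$
\[\Phi_\omega=\begin{cases}\max\big(4BG_\omega-B,\ u_{\alpha(\omega)}\circ F_\omega\big)&\text{on }\{G_\omega<1\},\\[2pt]4BG_\omega-B&\text{on }\{G_\omega>\frac12\}.\end{cases}\]
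The formulas agree on the overlap. So $\Phi_\omega$ is continuous and psh, and it equals $u_{\alpha(\omega)}\circ F_\omega$ on $\{G_\omega<1/4\}$. Put $\Phi=\sum_{\omega\in\Omega^0}\Phi_\omega$. By Lemmas~\ref{lemweight} and~\ref{lemcode}, $0\leq\Phi\leq e^{CR}$. Then (P1) gives
\begin{equation}\label{total}
\int_{U_{\alpha_0}(2r)}(dd^c\Phi)^n\leq e^{CR}.
\end{equation}

\subsection{Mass of the cells}

\begin{prop}\label{propmass}
Every $x\in Y_R\cap U_{\alpha_0}(r)$ is the center of an $R$-cell $W_x\subset U_{\alpha_0}(2r)$ such that $\int_{W_x}(dd^c\Phi)^n\geq c\,\delta^{2n}$.
\end{prop}

\begin{proof}
Let $\Omega_x\subset\Omega^0$ be the finite set formed by the words $\omega(x,\zeta)$, for $\zeta\in\D_R$, and by their prefixes. By Lemma~\ref{lemcode}(1) and~\eqref{qzero}, $G_\omega(x)=0$ for all $\omega\in\Omega_x$. Put $p_\omega=F_\omega(x)$. On the open set
\[O=\{y\in U_{\alpha_0}\,;\ G_\omega(y)<1/4\text{ for all }\omega\in\Omega_x\},\]
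consider the holomorphic map
\[\Theta=\big(\nu_{\alpha(\omega),p_\omega}\circ F_\omega\big)_{\omega\in\Omega_x}\colon O\to\C^q.\]
It vanishes at $x$. It is an embedding, because $\Omega_x$ contains the word of length zero.

Let $y\in O$ with $|\Theta(y)|\leq\delta$. For every $\omega\in\Omega_x$, the point $F_\omega(y)$ lies in $U_{\alpha(\omega)}(2r)$. By Lemma~\ref{lemgeom}(2), it also satisfies
\begin{equation}\label{near}
d_*(F_\omega(y),p_\omega)\leq C\delta,\qquad\ell_{\alpha(\omega)}(F_\omega(y))\geq\ell_{\alpha(\omega)}(p_\omega)-1.
\end{equation}
Apply this to the prefixes of a word $\omega\in\Omega_x$. Lemma~\ref{lemcode}(1) and~\eqref{qzero} show that $q_{s_j}(F_{\omega_j}(y))=0$ for all $j$, that is, $G_\omega(y)=0$. Hence $\{y\in O\,;\,|\Theta(y)|\leq\delta\}$ is a closed subset of
\[\overline{U_{\alpha_0}(2r)}\cap\bigcap_{\omega\in\Omega_x}\{G_\omega=0\},\]
which is a compact subset of $O$.

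Let $W_x$ be the connected component of $\{y\in O\,;\,|\Theta(y)|<\delta\}$ that contains $x$. It lies in $U_{\alpha_0}(2r)$. By the preceding paragraph, $\Theta$ embeds it properly in the ball of radius $\delta$ of $\C^q$. On $W_x$, we have $\Phi_\omega=u_{\alpha(\omega)}\circ F_\omega$ for all $\omega\in\Omega_x$, and the other $\Phi_\omega$ are psh. By~\eqref{depth} and~\eqref{hess}, the function $\Phi-c|\Theta|^2$ is therefore psh on $W_x$. Then (P1) and (P2) give
\[\int_{W_x}(dd^c\Phi)^n\geq c^n\int_{W_x}(dd^c|\Theta|^2)^n\geq c^nc_n\,\delta^{2n}.\]

It remains to check that $W_x$ is an $R$-cell. Take $H_0=\id$, and $H_\zeta=F_{\omega(x,\zeta)}$ for $\zeta\neq0$. Condition (a) follows from~\eqref{near} and Lemma~\ref{lemcode}(3), since $C\delta\leq e^{-2R}$. The germ of $f_{s_j}$ at $p_j$ induces the holonomy along the flow path from $p_j$ to $p_{j+1}$. By Lemma~\ref{lemcode}(2), the germ of $H_\zeta$ at $x$ thus induces the holonomy along $\phi_x([0,\zeta_m])$. The path $\phi_x([\zeta_m,\zeta])$ stays in the central plaque of $\kappa_{\phi_x(\zeta)}$, which gives (b).
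\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
By~\eqref{total} and Proposition~\ref{propmass}, a family of pairwise disjoint cells $W_x$, with $x\in Y_R\cap U_{\alpha_0}(r)$, has at most $e^{CR}$ members. Take a maximal family $(W_{x_j})$. For any $x\in Y_R\cap U_{\alpha_0}(r)$, the cell $W_x$ meets some $W_{x_j}$. Proposition~\ref{propcell} and the triangle inequality then give $d_{c_1R}(x,x_j)\leq Ce^{-c_1R}$. Letting $\alpha_0$ vary, we cover $Y_R$ by $e^{CR}$ balls of radius $Ce^{-c_1R}$ for $d_{c_1R}$.

If $x\notin Y_R\cup E$, then $\ell\geq e^R$ on $\phi_x(\overline\D_R)$, by~\eqref{lip}. By Lemma~\ref{lemeta}, $\eta\leq C\exp(R-e^R)$ on this set, so it has diameter at most $e^{-R}$. The latter is also true for $x\in E$. Hence $d_R(x,y)\leq d(x,y)+2e^{-R}$ for $x,y\notin Y_R$. It follows that $M\setminus Y_R$ is covered by $Ce^{2nR}$ balls of radius $4e^{-R}$ for $d_R$.

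Altogether, $N(M,c_1R,Ce^{-c_1R})\leq e^{CR}$ for all large $R$. Therefore $h(\fol)\leq C/c_1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cordeg}]
Let $\pi\colon\widetilde M\to M$ be the blow-up of the degenerate singularities. Consider a chart $z=(z_1,z_1w)$ of $\widetilde M$, and let $X_{d,1}$ be the first component of $X_d$. The lifted foliation $\widetilde\fol$ is generated by
\[z_1\big(X_{d,1}(1,w)+O(z_1)\big)\frac\partial{\partial z_1}+\big(V(w)+O(z_1)\big)\cdot\frac\partial{\partial w},\]
where $V$ represents the section induced by $X_d$. At a zero of $V$ we have $X_{d,1}(1,w)\neq0$, since $X_d$ vanishes only at $0$. So all the singularities of $\widetilde\fol$ are non-degenerate.

The exceptional divisors are invariant, and their leaves are hyperbolic. For $n=2$, such a leaf is a sphere with $d+1\geq3$ punctures. For $n\geq3$, this is the theorem of Lins Neto and Glutsyuk recalled in the introduction. The other leaves are those of $\fol$. By Theorem~\ref{mainthm}, $h(\widetilde\fol)<\infty$. Finally, $\pi$ is onto and Lipschitz, and $\pi\circ\phi_x=\phi_{\pi(x)}$ up to a rotation, for all $x\in\widetilde M$. Hence $h(\fol)\leq h(\widetilde\fol)$.
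\end{proof}

\section{A foliation with infinite entropy}\label{secinf}

\subsection{The foliation}

Let $M$ be as in Theorem~\ref{thminf}. Choose rational functions $z,u,a,v,y_5,\dots,y_n$ that form local coordinates centered at some point of $M$. After multiplication by a large constant, they identify an open set $P\subset M$ with the polydisk of radius $20$. Consider the rational vector field on $M$ given in these coordinates by
\[X=au(z-1)\left(2\pi iz\frac\partial{\partial z}+a\frac\partial{\partial u}+\frac\partial{\partial v}\right)-\big(u(z-1)+\pi ia(z+1)\big)\,v\frac\partial{\partial v}.\]
Dividing locally by its divisor of zeros and poles, we obtain a foliation $\fol$ with singular set of codimension at least~$2$. At the points of $P$ where $X\neq0$, it is regular and generated by $X$. Since $M$ is compact and Kobayashi hyperbolic, the holomorphic maps $\D\to M$ have uniformly bounded derivative at $0$. So $\fol$ is Brody-hyperbolic.

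For $T>0$, consider the equation
\begin{equation}\label{ode}
v'(s)=1-Tb(s)v(s),\qquad\text{where}\quad b(s)=1+\frac{\pi\cot\pi s}s.
\end{equation}
Its solutions can be continued along every path in $\C\setminus\Z$. For any solution, put
\[\Gamma(s)=\big(e^{2\pi is},\ s/T,\ 1/T,\ v(s),\ 0,\dots,0\big).\]
Along $\Gamma$ we have $Tb=\frac1a+\frac{\pi i(z+1)}{u(z-1)}$, so $X=au(z-1)\,\Gamma'$, and the $z$-component of $X$ does not vanish. Thus, as long as it stays in $P$, $\Gamma$ parametrizes a leaf, which is locally a graph over the $z$-axis.

\subsection{Resonances}

Let $K$ be a large integer, and let $T\geq K^2$ be an integer. Let $v_T$ be the solution of~\eqref{ode} on the upper half-plane that vanishes at $s_0=K+i$, and let $\Gamma_T$ be the corresponding curve. For an integer $k\in(3K,4K)$, put
\[Q=\{2K<\Re s<5K,\ \tfrac1{10}<\Im s<K\},\qquad A_k=\{\tfrac18<|s-k|<\tfrac38\},\qquad s_*=3K+\tfrac i4.\]
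Let $\gamma_k\colon[0,1]\to Q\cup A_k$ be the path that goes horizontally from $s_*$ to $k+\frac i4$, and then clockwise along three quarters of the circle $|s-k|=\frac14$, ending at $k-\frac14$. Let $\widehat v_T$ be the continuation of $v_T$ along $\gamma_k$, defined on the disk $\Delta_k=\{|s-k+\frac14|\leq\frac1{100}\}$.

\begin{lem}\label{lemres}
\begin{enumerate}
\item We have $|v_T|\leq1$ on $Q$.
\item If $k$ divides $T$, then $v_T$ extends holomorphically to $A_k$, and $|v_T|\leq1$ there.
\item If $k$ does not divide $T$, then $|\widehat v_T|>2$ on $\Delta_k$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $F$ be a primitive of $b$ on the upper half-plane, continued along paths when needed. Then
\[v_T(s)=e^{-TF(s)}\int_{s_0}^se^{TF}.\]
On $G=\{s\,;\ \Re s\geq K,\ \operatorname{dist}(s,\Z)\geq\frac1{20}\}$, the function $\cot\pi s$ is bounded independently of $K$. So $|b-1|\leq\frac1{100}$ on $G$ for large $K$. Call \emph{forward} a polygonal path in $G$ which starts at $s_0$, moves to the right, and has slopes in $[-10,10]$. Parametrize such a path by $t=\Re s$. Then $|ds/dt|\leq11$ and $\frac d{dt}\Re F\geq\frac12$. The continuation of $v_T$ along a forward path therefore satisfies
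\begin{equation}\label{forward}
|v_T|\leq11\int_0^\infty e^{-Tt/2}\,dt=\frac{22}T\leq1.
\end{equation}
The segment from $s_0$ to any point of $Q$ is a forward path. This proves (1).

The residue of $b$ at $k$ is $1/k$. On the disk $\{|s-k|<1\}$, the function $e^{TF}$ is thus $(s-k)^{T/k}$ times a holomorphic function without zeros. Put $I=\int_{s_0}^ke^{TF}$, along a path in the upper half-plane. Then
\[v_T=Ie^{-TF}+e^{-TF}\int_k^se^{TF},\]
and termwise integration shows that the second term is single-valued on this disk.

If $k$ divides $T$, the first term is also single-valued on the punctured disk. Every point of $A_k$ is the end of a forward path that reaches $k-\frac34$ through the upper half-plane and then stays in the punctured disk, passing above or below $k$. So~\eqref{forward} gives (2).

Suppose that $k$ does not divide $T$. From now on, $v_T$ and $F$ denote the branches obtained by crossing the interval $(k-1,k)$ from above. The branch $\widehat v_T$ differs from $v_T$ by one clockwise turn around $k$, so
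\begin{equation}\label{mono}
\widehat v_T=v_T+\big(e^{2\pi iT/k}-1\big)Ie^{-TF}\qquad\text{on }\Delta_k.
\end{equation}
Put $\mu=\Re F(k-\frac1{10})$, and split the integral $I$ at $k-\frac12$. By~\eqref{forward}, the first part has modulus
\[|v_T(k-\tfrac12)|\,e^{T\Re F(k-1/2)}\leq e^{T(\mu-1/3)}.\]
On the interval $(k-\frac12,k)$, the function $b$ is real, so $e^{TF}$ has constant argument. Keeping only the interval $[k-\frac1{10},k-\frac1{20}]$, on which $\Re F$ increases, we see that the second part has modulus at least $e^{T\mu}/20$. Hence $|I|\geq e^{T\mu}/40$.

On $\Delta_k$, we have $\Re F\leq\mu-\frac1{10}$ because $|b-1|\leq\frac1{100}$ on $G$, and $|v_T|\leq1$ by~\eqref{forward}. Moreover, $|e^{2\pi iT/k}-1|\geq2\sin(\pi/k)\geq1/K$. By~\eqref{mono},
\[|\widehat v_T|\geq\frac{e^{T/10}}{40K}-1>2\qquad\text{on }\Delta_k.\qedhere\]
\end{proof}

\subsection{Separation of the leaves}

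Put $x_T=\Gamma_T(s_*)\in P\setminus E$. Fix $\eps>0$ with the following property. If $p$ lies in the closed polydisk of radius $5$ and $d(p,q)<2\eps$, then $q\in P$ and each coordinate of $q$ is within $10^{-3}$ of the corresponding coordinate of $p$. This number does not depend on $K$.

\begin{prop}\label{propsep}
Let $T,T'\geq K^2$ be integers. Suppose that some integer $k\in(3K,4K)$ divides $T$ but not $T'$. Then $d_R(x_T,x_{T'})\geq2\eps$ for all $R\geq5\log K$.
\end{prop}

\begin{proof}
By Lemma~\ref{lemres}(1) and (2), $\Gamma_T$ maps $Q\cup A_k$ into $P$, hence holomorphically into $L_{x_T}$. Let $\widetilde\gamma$ be the lift of $\Gamma_T\circ\gamma_k$ under $\phi_{x_T}$ that starts at $0$.

The Poincar\'e density of $Q$ is at most $2/\operatorname{dist}(\cdot,\partial Q)$. To join $s_*$ to a point of the horizontal part of $\gamma_k$, go up to height $K/2$, across, and down. This shows that their Poincar\'e distance in $Q$ is at most $4\log K+C$. The circular part of $\gamma_k$ has bounded Poincar\'e length in $A_k$. Since $Q$ is simply connected, the Schwarz--Pick lemma shows that $\widetilde\gamma$ stays in $\D_{4\log K+C}\subset\D_R$.

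Suppose that $d_R(x_T,x_{T'})<2\eps$. For some $\theta$, the path $\beta=\phi_{x_{T'}}(e^{i\theta}\widetilde\gamma)$ is then $2\eps$-close to $\Gamma_T\circ\gamma_k$ at all times. It is a path in $L_{x_{T'}}$ that starts at $x_{T'}$. The path $\Gamma_T\circ\gamma_k$ lies in the polydisk of radius $5$, and it satisfies $|z|\geq e^{-\pi/2}>\frac15$ and $|v|\leq1$. So $\beta$ stays in $P$ and satisfies $|v\circ\beta|\leq2$. Moreover, $z\circ\beta=e^{2\pi i\lambda}$ for a path $\lambda$ with $\lambda(0)=s_*$ and $|\lambda-\gamma_k|\leq\frac1{100}$.

Continue $\Gamma_{T'}$ along $\lambda$. The set of times at which $\beta=\Gamma_{T'}\circ\lambda$ contains $0$ and is closed. It is also open, since near such a point the leaf is the graph over the $z$-axis parametrized by $\Gamma_{T'}$. So equality holds at all times. The path $\gamma_k$ stays at distance at least $\frac14$ from $\Z$, so the linear homotopy from $\gamma_k$ to $\lambda$ avoids $\Z$. Therefore $v(\beta(1))=\widehat v_{T'}(\lambda(1))$, with $\lambda(1)\in\Delta_k$. This contradicts Lemma~\ref{lemres}(3).
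\end{proof}

\begin{proof}[Proof of Theorem~\ref{thminf}]
Given a large $R$, let $K=\lfloor e^{R/5}\rfloor$, and let $\mathcal P$ be the set of primes in $(3K,4K)$. By the prime number theorem, $\card\mathcal P\geq K/(2\log K)$. For $S\subset\mathcal P$, put $T_S=K^2\prod_{k\in S}k$. A prime $k\in\mathcal P$ divides $T_S$ if and only if $k\in S$. By Proposition~\ref{propsep}, the points $x_{T_S}$ are at mutual $d_R$-distance at least $2\eps$. No open $d_R$-ball of radius $\eps$ contains two of them, so
\[N(M,R,\eps)\geq2^{K/(2\log K)}\geq\exp\big(e^{R/6}\big).\qedhere\]
\end{proof}

\end{document}
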